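\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
\newcommand{\mc}{\mathcal}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\be}{\mathbf{e}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[On undecidable conjugacy in Cremona groups]{On undecidable conjugacy in Cremona groups and finitely generated difference fields}
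\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over every field, the conjugacy problem in the Cremona group is undecidable once the rank is large enough. Thus no algorithm decides whether two automorphisms of a fixed rational function field define isomorphic difference fields. In characteristic zero, we show that the linearization problem is undecidable for every nontrivial finite group. It is undecidable even for involutions whose fixed field is purely transcendental.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the effective theory of \emph{difference fields}, that is, fields with a distinguished automorphism. Two automorphisms of the same field define isomorphic difference fields exactly when they are conjugate. We ask whether conjugacy can be decided when the field is a field of rational functions in finitely many variables, so that an automorphism is just a finite list of formulas. We show that it cannot, in any characteristic. In characteristic zero, one cannot even decide whether an automorphism of order two is conjugate to the change of sign of one variable.

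\subsection{Difference fields and conjugacy}
Rabin \cite{Rabin60} showed that every computable field $\mc F$ has a computable algebraic closure. Harrison-Trainor, Melnikov, and Miller \cite{HMM} studied which maps defined on $\mc F$ extend effectively to this closure. They proved that all computable embeddings into computable algebraically closed fields extend if and only if $\mc F$ has a splitting algorithm. They also found computable difference fields that embed computably in no computable difference closed field. Conjugacy is central to their treatment of automorphisms: the embedding of $\mc F$ into its closure is allowed to vary, so one has to diagonalize against whole conjugacy classes.

Their negative results use fields with no splitting algorithm. A rational function field over a prime field has a splitting algorithm, and so its automorphisms all extend effectively. Moreover, the theory of difference closed fields is decidable \cite{CH}. One might therefore hope that difference fields of this kind can be classified effectively.

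The group of $k$-automorphisms of $k(y_1,\ldots,y_d)$ is the \emph{Cremona group} $\Cr_d(k)$. Its elements correspond to the birational transformations of $\PP^d_k$. An element is given to an algorithm as the list of the images of the variables. We regard $\Cr_d(k)$ as a subgroup of $\Cr_{d+1}(k)$, acting trivially on the last variable. Two elements are \emph{stably conjugate over $k$} if they are conjugate in $\Cr_{d'}(k)$ for some $d'$.

\subsection{The first main result}
Our first problem is Dehn's conjugacy problem for these groups:
\begin{quote}
\emph{Is there an algorithm which decides whether two elements of $\Cr_d(k)$ are conjugate?}
\end{quote}

Finitely generated subgroups of Cremona groups have solvable word problem \cite{Cornulier}. For plane transformations of exponential degree growth, Blanc and Cantat \cite{BC} bounded the degree of a conjugating map. Birational maps of bounded degree can be searched for effectively over an algebraically closed field; see Truong \cite{Truong}. On the negative side, some finitely generated linear groups have unsolvable conjugacy problem \cite{Miller71}. That result depends on confining the conjugating element to the subgroup, and it does not apply to conjugacy in the full Cremona group. Poonen \cite{Poonen} surveys related decision problems in algebraic geometry.

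Below, $\varnothing'$ is the halting problem, coded as a set of positive integers.

\begin{thm}\label{thm:conj}
Let $\mathbb F$ be a prime field. There are a number $d$, an element $\sigma\in\Cr_d(\mathbb F)$, and a computable sequence $\sigma_1,\sigma_2,\ldots$ in $\Cr_d(\mathbb F)$ such that:
\begin{enumerate}
\item if $n\in\varnothing'$, then $\sigma_n$ is conjugate to $\sigma$ in $\Cr_d(\mathbb F)$;
\item if $n\notin\varnothing'$, then $\sigma_n$ is not stably conjugate to $\sigma$ over any extension of $\mathbb F$.
\end{enumerate}
\end{thm}

So for every field $k$ and all large $d$, conjugacy in $\Cr_d(k)$ is undecidable, already for inputs with coefficients in the prime field. When $k$ is computable, conjugacy is c.e., and hence it is $\Sigma^0_1$-complete. Taking $k$ algebraically closed, we also see that no computable function of two conjugate maps bounds the least degree of a conjugating map.

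\subsection{The second main result}
The most studied case of conjugacy is the \emph{linearization problem}, which asks whether a given finite subgroup of $\Cr_d(k)$ is conjugate to a group of projective linear transformations. In the plane it goes back to Bertini's classification of involutions (see \cite{BB}); for arbitrary finite groups see Pinardin, Sarikyan, and Yasinsky \cite{PSY}. In higher dimension many obstructions to linearization are known, and Kresch and Tschinkel \cite{KTsurvey} survey them. This leads to our second problem:
\begin{quote}
\emph{Which group actions on rational function fields can be recognized, up to conjugacy, by an algorithm?}
\end{quote}

The trivial action can of course be recognized. Once enough variables are added, no other action of a finite group can. This is analogous to the theorem of Adian and Rabin \cite{Adian,Rabin58}, by which no finitely presented group can be recognized from its presentations.

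\begin{thm}\label{thm:recog}
Let $G$ be a finitely generated subgroup of $\Cr_N(\Q)$. Suppose that some element of $\Q(y_1,\ldots,y_N)$ has a finite $G$-orbit with more than one element. There are a number $d\geq N$, an element $g\in G$, and a computable sequence of embeddings $\rho_n\colon G\to\Cr_d(\Q)$ such that:
\begin{enumerate}
\item if $n\in\varnothing'$, then $\rho_n$ is conjugate in $\Cr_d(\Q)$ to the inclusion of $G$;
\item if $n\notin\varnothing'$, then for no field $k\supseteq\Q$ is $\rho_n(g)$ stably conjugate over $k$ to an element of $\Cr_N(k)$.
\end{enumerate}
\end{thm}

The hypothesis holds for every nontrivial finite $G$. It also holds for the group generated by an arbitrary automorphism, once we extend that automorphism by changing the sign of a new variable.

\begin{corollary}\label{cor:lin}
Let $G$ be a nontrivial finite group and $k$ a field of characteristic zero. For all large $d$, no algorithm decides whether a given embedding $G\to\Cr_d(\Q)$ is linearizable over $k$. The same is true for stable linearizability.
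\end{corollary}

The most obvious invariant of an automorphism is its fixed field. The undecidability remains when this invariant is held constant as well.

\begin{thm}\label{thm:fixed}
Let $G\leq\Cr_1(\Q)$ be generated by $g\colon y_1\mapsto-y_1$. In Theorem~\ref{thm:recog} one can arrange that the fixed field of every involution $\rho_n(g)$ is purely transcendental over $\Q$, with a generating transcendence basis computable from $n$.
\end{thm}

\subsection{Applications to extending automorphisms}
The extension problem of \cite{HMM} has a finitely generated counterpart, in which the algebraic closure is replaced by a rational function field. Here every automorphism is computable, and the difficulty is to tell whether an extension exists.

\begin{corollary}\label{cor:ext}
For some $d$ there is no algorithm which, given algebraically independent $f,f'\in\Q(y_1,\ldots,y_d)$, decides whether the automorphism of $\Q(f,f')$ exchanging $f$ and $f'$ extends to an automorphism of $\Q(y_1,\ldots,y_d)$.
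\end{corollary}

\subsection{The method}
The proof has three steps.

First we code $\varnothing'$ into systems of quadratic forms over a function field. Expressing multiplication through the dependence of points on an elliptic curve, and testing dependence by a quadratic form, is an idea of Kim and Roush \cite{KR}; see also Eisentr\"ager \cite{Eis}. Pop \cite{Pop} used Pfister forms to measure transcendence degree. We need a coding that produces zeros over $\Q(t_1,\ldots,t_6)$ when $n\in\varnothing'$ and excludes them modulo a prime when $n\notin\varnothing'$. We get one by testing three dependences at a time.

Next we add to the zero set finitely many points, permuted freely by a finite group, and we form a sum of many copies of the system with variable coefficients. Each zero of the original system gives a large linear subspace of the resulting intersection of quadrics. The classical projection from this subspace is then a system of rational coordinates. The added points always supply such coordinates. A zero fixed by the group supplies coordinates in which the action is linear.

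Finally we must show that, without a fixed zero, no change of coordinates at all linearizes the action. We twist the variety, in the spirit of Duncan and Reichstein \cite{DR}, by taking its points in a valued difference field. We then follow the reduction of a rational curve, as in the specialization of $R$-equivalence \cite{Kollar}. A version of Springer's valuation argument (see \cite[Chapter VI]{Lam}) confines the reduced curve to a single fibre. Degeneration as a source of birational obstructions is familiar from \cite{Voisin,CTP,NO}, and from \cite{KT} for group actions.

\subsection{The structure of the paper}
Section~\ref{sec:prelim} collects the background. The three steps above occupy \S\ref{sec:coding}, \S\ref{sec:construction}, and \S\ref{sec:obstruction}, and together they prove Theorem~\ref{thm:general}. In \S\ref{sec:applications} we deduce the results stated above and pose some questions.

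\section{Preliminaries}\label{sec:prelim}

\subsection{Ground rings and an elliptic curve}\label{ss:ground}
We work over a discrete valuation ring $\Lambda$ with uniformizer $\tau$, residue field $\Fp$, and fraction field $k_0$. There are two cases, and each comes with an auxiliary field $k_1$.
\begin{enumerate}
\item[(a)] $\Lambda=\Z_{(p)}$ with $p\equiv1\pmod 3$, and $\tau=p$, $k_0=\Q$, $k_1=\Q(\zeta_3)$.
\item[(b)] $\Lambda=\Fp[\tau]_{(\tau)}$ with $p$ any prime, and $k_0=\Fp(\tau)$, $k_1=\Fp$.
\end{enumerate}
From now on $k$ denotes an algebraic closure of $k_0$. Fix an extension $v$ of the valuation to $k$. Its value group is $\Q$ and its residue field is $\kappa=\overline{\mathbb F}_p$.

We fix an elliptic curve $E$ over $\Lambda$, given by a Weierstrass equation over $\Z$ or $\Fp$, with two properties:
\begin{enumerate}
\item[(E1)] $R=\End(E_\kappa)$ is the maximal order of an imaginary quadratic field, and $R$ also acts on $E$ over $k_1$;
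\item[(E2)] the abscissa $x\colon E\to\PP^1$ has a simple zero on $E_\kappa$.
\end{enumerate}
In case (a), take $y^2=x^3+1$, which has ordinary reduction, so that $R=\Z[\zeta_3]$. In case (b), there is an ordinary curve over $\Fp$ of trace $1$ whose endomorphism ring is maximal \cite[Theorems 4.1 and 4.2]{Waterhouse}. We obtain (E2) by translating $x$. Indeed, for odd $p$ the curve has a rational point of order $p$, and for $p=2$ the map $x$ has only one finite branch point.

\begin{fact}[Matiyasevich \cite{Mat}, Denef \cite{Denef}]\label{fact:h10}
There is a finite system $\Sigma$ of equations of the forms $\xi_a+\xi_{a'}=\xi_{a''}$ and $\xi_a\xi_{a'}=\xi_{a''}$, in unknowns $\xi_0,\xi_1,\ldots$, such that a positive integer $n$ lies in $\varnothing'$ if and only if $\Sigma$ has a solution in $R$ with $\xi_0=n$ and $\xi_1=1$.
\end{fact}

The cited theorems say that c.e.\ sets are Diophantine over $\Z$, and that $\Z$ is Diophantine over $R$. Coefficients from $R$ are removed by adding an unknown subject to the minimal polynomial of a generator of $R$; the two roots are exchanged by an automorphism. Further unknowns then bring the equations into the stated form.

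\subsection{Valuations}
The value of a vector over a valued field is the least value of a coordinate. A point of projective space is \emph{reduced} by scaling its coordinate vector to have value $0$ and taking residues. The \emph{Gauss valuation} on $\mc M(y_1,\ldots,y_N)$, for a valued field $\mc M$, gives a polynomial the value of its vector of coefficients. The following is immediate from this definition.

\begin{fact}\label{fact:gauss}
Suppose that $u_1,\ldots,u_N\in\mc M(y_1,\ldots,y_N)$ have value $0$, and that their residues are algebraically independent over the residue field of $\mc M$. Then the substitution $y_i\mapsto u_i$ preserves the Gauss valuation.
\end{fact}

We say that $g\in\Cr_N(k_0)$ has \emph{good reduction} if $g(y_1),\ldots,g(y_N)$ satisfy this hypothesis with $\mc M=k_0$. They then satisfy it over every valued extension of $k_0$. An element of $\Cr_N(\Q)$ has good reduction at all but finitely many primes, because its Jacobian determinant is nonzero.

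The next lemma is an elementary form of the specialization of $R$-equivalence. Let $\Omega\supseteq k$ be a valued field with value group $\Q$ and residue field $\widetilde\Omega$. We identify morphisms $\psi\colon\PP^1_\Omega\to\PP^M_\Omega$ with points $\psi(T)\in\PP^M(\Omega(T))$. For $c\in k^*$, let $\psi_c\in\PP^M(\widetilde\Omega(T))$ be the reduction of $\psi(cT)$ for the Gauss valuation.

\begin{lem}\label{lem:chain}
There are $c_1,\ldots,c_l\in k^*$ such that $\psi_{c_1}(0)$ is the reduction of $\psi(0)$, $\psi_{c_l}(\infty)$ is the reduction of $\psi(\infty)$, and $\psi_{c_j}(\infty)=\psi_{c_{j+1}}(0)$ for $1\leq j<l$.
\end{lem}

\begin{proof}
Write $\psi(T)=\sum_{i=0}^D a_iT^i$ with vectors $a_i$, where $a_0$ and $a_D$ are nonzero. If $D=0$, take $l=1$ and $c_1=1$. Otherwise let $0=i_0<\cdots<i_l=D$ be the abscissas of the vertices of the lower convex hull of the points $(i,v(a_i))$. Choose $c_j$ so that $-v(c_j)$ is the slope of the $j$th edge. The least of the values $v(a_ic_j^i)$ is attained first at $i_{j-1}$ and last at $i_j$. Hence $\psi_{c_j}(0)$ and $\psi_{c_j}(\infty)$ are the reductions of $[a_{i_{j-1}}]$ and $[a_{i_j}]$.
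\end{proof}

By the Segre embedding, the lemma also holds for maps to a product of projective spaces.

\subsection{Points in difference fields}
Let $X$ be a variety over $k$ with a birational self-map $f$, and let $(\Omega,\sigma)$ be a difference field containing $k$, with $\sigma$ trivial on $k$.

\begin{defn}
A point $a\in X(\Omega)$ is a \emph{$\sigma$-point} if $f$ is defined at $a$ and $f(a)=\sigma(a)$.
\end{defn}

We use the same letter for an automorphism of a function field and for the birational map that induces it.

\begin{lem}\label{lem:transport}
Let $\varphi\colon X\dashrightarrow X'$ be birational over $k$, with $\varphi f=f'\varphi$. There is a dense open $U\subseteq X$, mapped isomorphically onto an open subset of $X'$, such that for every $(\Omega,\sigma)$ a point $a\in U(\Omega)$ is a $\sigma$-point if and only if $\varphi(a)$ is.
\end{lem}

\begin{proof}
Let $\varphi$ be an open immersion on $U_0$. Choose a dense open $U\subseteq U_0$ such that $f$ is defined on $U$, $f(U)\subseteq U_0$, and $f'$ is defined on $\varphi(U)$. For $a\in U(\Omega)$ we have $\sigma(\varphi(a))=\varphi(\sigma(a))$ and $f'(\varphi(a))=\varphi(f(a))$. Now use that $\varphi$ is injective on $U_0(\Omega)$.
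\end{proof}

\section{Coding the Halting Problem by Quadratic Forms}\label{sec:coding}

Let $t=(t_1,\ldots,t_6)$ be variables, and put
\[ \mc K=k_0(t),\qquad \mc L_0=\kappa(E^6). \]
The six projections are points $\pi_1,\ldots,\pi_6\in E(\mc L_0)$. We map $\Lambda[t]$ to $\mc L_0$ by reducing modulo $\tau$ and sending $t_i$ to $x(\pi_i)$, and we denote this map by a bar.

\begin{prop}\label{prop:coding}
There are numbers $e,m_0$ and an algorithm which, given $n\geq1$, outputs quadratic forms $q_1,\ldots,q_{m_0}$ in variables $z_1,\ldots,z_e$ over $\Lambda[t]$ such that:
\begin{enumerate}
\item if $n\in\varnothing'$, the $q_i$ have a nontrivial common zero over $\mc K$;
\item if $n\notin\varnothing'$, the $\bar q_i$ have no nontrivial common zero over $\mc L_0$.
\end{enumerate}
\end{prop}

We begin with a test for dependence. Every rational map $E_\kappa^6\dashrightarrow E_\kappa$ is a translate of a homomorphism. So $E(\mc L_0)/E(\kappa)$ is the free $R$-module on $\pi_1,\ldots,\pi_6$. Let $\mc V$ be the six-dimensional vector space that it spans over the fraction field of $R$.

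Put $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$. Given points $A=(A_1,\ldots,A_6)$ of $E$ over a field, with $x(A_i)=(u_i:u_i')$, consider the form
\[ f_A=\sum_{\mu\in\{0,\ldots,\ell-1\}^6}\Big(\prod_{i=1}^6u_i^{\mu_i}(u_i')^{\ell-1-\mu_i}\Big)Y_\mu^{\ell} \]
in the $\ell^6$ variables $Y_\mu$. It is well defined up to a scalar.

\begin{lem}\label{lem:test}
\leavevmode
\begin{enumerate}
\item If $A_1,\ldots,A_6$ are defined over a field $\mc M$ of transcendence degree at most $3$ over $k_1$, then $f_A$ has a nontrivial zero over $\mc M$.
\item If $A_1,\ldots,A_6\in E(\mc L_0)$ are linearly independent in $\mc V$, then $f_A$ has no nontrivial zero over $\mc L_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that no coefficient of $f_A$ vanishes. In case (b), $\mc M$ is a $C_4$ field by the theorems of Chevalley and Lang--Nagata \cite[II.4.5]{Serre}. Thus every form of degree $\ell$ in more than $\ell^4$ variables has a nontrivial zero.

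In case (a), $f_A$ is a scalar multiple of a $6$-fold Pfister form. Since $k_1$ is totally imaginary, $\mc M$ has $2$-cohomological dimension at most $2+3=5$ \cite[II.4.2 and II.4.4]{Serre}. By Voevodsky's theorem \cite{Voevodsky}, the sixth Milnor $K$-group of $\mc M$ modulo $2$ is $H^6(\mc M,\Z/2)=0$. This group maps onto $\mathfrak I^6/\mathfrak I^7$, where $\mathfrak I$ is the fundamental ideal of the Witt ring. So $f_A\in\mathfrak I^7$. By the Arason--Pfister theorem \cite[X.5.1]{Lam}, a nonzero anisotropic form in $\mathfrak I^7$ has dimension at least $2^7$. Hence $f_A$ is isotropic.

(2) The map $A\colon E_\kappa^6\to E_\kappa^6$ is an isogeny followed by a translation. So $\mc L_0$ is a finite purely inseparable extension of the function field $\mc M$ of an \'etale cover of the target. Let $o$ be a simple zero of $x$. At a point of the cover above $(o,\ldots,o)$, the functions $x(A_i)$ form a regular system of parameters. Thus $\mc M$ has a valuation whose value group $\Z^6$ has their values as a basis.

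Extend this valuation to $\mc L_0$. The value group grows by an index which is a power of $p$, and so is prime to $\ell$. The coefficients of $f_A$ therefore have pairwise distinct values modulo $\ell$ times the value group. At a nonzero vector, the nonzero terms of $f_A$ have distinct values and cannot sum to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coding}]
Let $\Sigma$ be as in Fact~\ref{fact:h10}.

\medskip
\noindent\emph{Construction.}
Given points $P_1,\ldots,P_6$ of $E$, we introduce an unknown point $U_{a,i}$ of $E$ for each unknown $\xi_a$ and each $i\leq6$. Its intended value is $\xi_aP_i$. The \emph{test pairs} are the following, for all $i\neq j$:
\begin{enumerate}
\item[(T1)] $(P_i,\ U_{a,i})$, for each $a$;
\item[(T2)] $(P_i+P_j,\ U_{a,i}+U_{a,j})$, for each $a$;
\item[(T3)] $(P_i+U_{a,j},\ U_{a',i}+U_{a'',j})$, for each equation $\xi_a\xi_{a'}=\xi_{a''}$ of $\Sigma$.
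\end{enumerate}
We impose two groups of conditions.
\begin{enumerate}
\item[(C1)] For all $i$ we have $U_{0,i}=nP_i$ and $U_{1,i}=P_i$, and $U_{a,i}+U_{a',i}=U_{a'',i}$ for each equation $\xi_a+\xi_{a'}=\xi_{a''}$ of $\Sigma$.
\item[(C2)] Whenever $A$ is the concatenation of three test pairs, $f_A$ vanishes at a new unknown point of $\PP^{\ell^6-1}$.
\end{enumerate}

Let $S$ be the coordinate ring of $(E\setminus\{0\})^{12}$ over $\Lambda$, with tautological points $P_i,P_i'$. If we write $P'_i$ for $nP_i$, the conditions define a projective $S$-scheme which does not depend on $n$. Embed it in a projective space. Multiplying its equations by all monomials of suitable degrees, we may give them a common degree $2D$ without changing their zeros over fields. The $D$-uple embedding turns them into quadrics, and its image is itself cut out by quadrics. We obtain a fixed finite list of quadratic forms over $S$. For any homomorphism from $S$ to a field, these forms have a nontrivial common zero in that field exactly when the conditions are solvable there.

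Let $\mc O=\Lambda[t]_{(\tau)}$. Obtain $\mc O'$ from $\mc O$ by adjoining the ordinates of points $P_i$ of $E$ with $x(P_i)=t_i$, and in case (a) also $\zeta_3$. Then $\mc O'$ is free of finite rank over $\mc O$, and $\mc K'=\mc O'\otimes_{\mc O}\mc K$ is a field containing $k_1$. Modulo any maximal ideal of $\mc O'$, the point $P_i$ has abscissa transcendental over $\Fp$, and so has infinite order. Hence the affine coordinates of $nP_i$ lie in $\mc O'$. We can compute them by the group law.

Substitute $P_i$ and $nP_i$ into our forms over $S$. Expand each variable in a fixed basis of $\mc O'$ over $\mc O$, and take the components of the forms in this basis. Finally clear denominators, multiplying by a unit of $\mc O$. The results are $q_1,\ldots,q_{m_0}$.

\medskip
\noindent\emph{Verification.}
Suppose that $n\in\varnothing'$. Take a solution of $\Sigma$ with $\xi_0=n$ and $\xi_1=1$, and put $U_{a,i}=\xi_aP_i$. Then (C1) holds. In every test pair the second point is an $R$-multiple of the first. So any three test pairs are defined over a subfield of $\mc K'$ of transcendence degree at most $3$ over $k_1$. By Lemma~\ref{lem:test}(1), we can satisfy (C2) over $\mc K'$. This gives a nontrivial zero of the $q_i$ over $\mc K$.

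Now suppose that the $\bar q_i$ have a nontrivial zero over $\mc L_0$. We must show that $n\in\varnothing'$. The ring $\mc O'\otimes_{\mc O}\mc L_0$ is a product of copies of $\mc L_0$, and in each of them $P_i=\pm\pi_i$. Our zero is nontrivial in at least one factor. So (C1) and (C2) have a solution in $\mc L_0$ in which $P_1,\ldots,P_6$ form an $R$-basis of $E(\mc L_0)/E(\kappa)$.

Choose a maximal collection of test pairs whose members, taken together, are linearly independent in $\mc V$. By Lemma~\ref{lem:test}(2) it contains at most two pairs. Let $\mc V'$ be the quotient of $\mc V$ by their span. Then $\dim\mc V'\geq2$, and by maximality every test pair is linearly dependent in $\mc V'$. For the rest of the proof we work in $\mc V'$, which is spanned by the $P_i$.

If $P_i\neq0$, then (T1) gives $U_{a,i}=\xi_{a,i}P_i$ for a unique $\xi_{a,i}$ in the fraction field of $R$. If $P_i$ and $P_j$ are independent, then (T2) gives $\xi_{a,i}=\xi_{a,j}$. If they are nonzero and proportional, then both are independent of some third $P_{j'}$, so again $\xi_{a,i}=\xi_{a,j}$. Write $\xi_a$ for the common value.

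The nonzero finitely generated module $\sum_iRP_i$ contains all the $U_{a,i}$. It is therefore stable under multiplication by $\xi_a$. So $\xi_a$ is integral over $R$, and $\xi_a\in R$ by (E1). By (C1), we have $\xi_0=n$ and $\xi_1=1$, and the additive equations of $\Sigma$ hold. For independent $P_i$ and $P_j$, (T3) says that the vectors $(1,\xi_a)$ and $(\xi_{a'},\xi_{a''})$ are dependent. So the multiplicative equations hold too, and $n\in\varnothing'$.
\end{proof}

\section{Constructing the Automorphisms}\label{sec:construction}

We now state Theorem~\ref{thm:recog} in a form that covers both cases of \S\ref{ss:ground}.

\begin{thm}\label{thm:general}
Let $\mc F=k_0(y_1,\ldots,y_N)$, let $G\leq\Cr_N(k_0)$ be finitely generated, and let $I\subseteq\mc F$ be a finite $G$-orbit. Suppose that $g\in G$ has good reduction and acts nontrivially on $I$. There are $d\geq N$ and a computable sequence of homomorphisms $\rho_n\colon G\to\Cr_d(k_0)$, each extending the action of $G$ on $\mc F$, such that:
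\begin{enumerate}
\item if $n\in\varnothing'$, then $\rho_n$ is conjugate to the inclusion of $G$ by an element of $\Cr_d(k_0)$ fixing $\mc F$ pointwise;
\item if $n\notin\varnothing'$, then for no field $k'\supseteq k_0$ is $\rho_n(g)$ stably conjugate over $k'$ to an element of $\Cr_N(k')$.
\end{enumerate}
\end{thm}

In this section we define $\rho_n$ and prove (1). We suppress $n$ from the notation where possible.

Let $\Gamma$ be the group of permutations of $I$ induced by $G$, and let $r=|\Gamma|$. We also write $g$ for the image of $g$ in $\Gamma$, which is not the identity. The field $\mc F_1=k_0(I)$ is Galois with group $\Gamma$ over its fixed field $\mc F_0$. Fix a basis $\omega_1,\ldots,\omega_r$ of $\mc F_1$ over $\mc F_0$. The matrix $(\gamma(\omega_\nu))_{\gamma,\nu}$ is invertible.

\subsection{The equations}
Consider vectors $\bx$ with coordinates $z_1,\ldots,z_e$ and $\eta_\gamma$, for $\gamma\in\Gamma$. The group $\Gamma$ fixes the $z_a$ and acts by $\delta(\eta_\gamma)=\eta_{\delta\gamma}$. Let $q_1,\ldots,q_{m_0}$ be the forms given by Proposition~\ref{prop:coding}. For $\gamma\in\Gamma$, let $Q_{1,\gamma},\ldots,Q_{m,\gamma}$ be the list
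\[ q_1,\ldots,q_{m_0},\qquad z_1\eta_\gamma,\ldots,z_e\eta_\gamma,\qquad \eta_\gamma\eta_{\gamma\delta}\quad(\delta\in\Gamma\setminus\{1\}), \]
with the $\delta$ in a fixed order. Thus $\delta(Q_{i,\gamma})=Q_{i,\delta\gamma}$. By repeating one of the $q_i$ we may assume that $m\geq N$.

Let $\be_\gamma$ be the vector with $\eta_\gamma=1$ and all other coordinates zero. Over any field, a common zero of all the $Q_{i,\gamma}$ is of one of two kinds:
\begin{equation}\label{eq:zeros}
\text{a multiple of some }\be_\gamma,\quad\text{or}\quad\text{a zero of the $q_i$ with all }\eta_\gamma=0.
\end{equation}

Put $J=\{0,\ldots,m\}\times\{1,\ldots,r\}$, and let $J^+$ consist of the pairs with positive first entry. We introduce variables $s=(s_j)_{j\in J}$ and $\theta$, and a vector of variables $\bx_j$ for each $j\in J$.

Next we choose a hypersurface whose reduction is birational to an abelian variety. Let
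\[ \mc L=\kappa(E^6\times E^J)\supseteq\mc L_0, \]
and let $\bar t_i,\bar s_j\in\mc L$ be the abscissas of the factors. The extension $\Fp(E^6\times E^J)/\Fp(\bar t,\bar s)$ is finite and separable. Choose a primitive element $\bar\theta$ which is integral over $\Fp[\bar t,\bar s]$, and let $\bar b\in\Fp[t,s,\theta]$ be its minimal polynomial. It remains irreducible over $\kappa$. The hypersurface $B=\{\bar b=0\}$ over $\kappa$ is birational to $E_\kappa^6\times E_\kappa^J$, and its generic point is
\[ \beta=(\bar t,\bar s,\bar\theta)\in B(\mc L). \]
Lift $\bar b$ to a polynomial $b\in\Lambda[t,s,\theta]$ which is monic in $\theta$. It does not depend on $n$.

Define
\begin{align*}
\lambda(\bx)&=\sum_{a=1}^e s_{0,1}^{\,a}\,z_a(\bx)+\sum_{\gamma\in\Gamma}\eta_\gamma(\bx),\\
\Phi_{i,\gamma}&=\sum_{j\in J}s_j\,Q_{i,\gamma}(\bx_j),\\
H_{i,\gamma}&=\tau\sum_{\nu=1}^r\eta_\gamma(\bx_{0,\nu})\,\lambda(\bx_{i,\nu})-b\,\Phi_{i,\gamma}.
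\end{align*}
Let $Z$ be the affine $k_0$-scheme, in the variables $t,s,\theta,(\bx_j)_{j\in J}$, defined by the $mr$ equations $H_{i,\gamma}=0$. The group $\Gamma$ acts on each $\bx_j$ as above and fixes $t,s,\theta$. Since $\lambda$ is invariant, $\delta(H_{i,\gamma})=H_{i,\delta\gamma}$, and so $\Gamma$ acts on $Z$.

We call a geometric point \emph{special} if it satisfies
\[ b=0,\qquad \bx_j=0\ \text{ for }j\in J^+,\qquad \det\big(\eta_\gamma(\bx_{0,\nu})\big)_{\gamma,\nu}\neq0. \]
Special points lie on $Z$. Since $b$ is monic in $\theta$, they exist for all values of $t$ and $s$.

\subsection{Coordinates from a zero}
Let $S$ be either $k_0[t]$ or $\mc K$, and let $Z_S=Z\otimes_{k_0[t]}S$. Let $\bh$ be a common zero of the $Q_{i,\gamma}$ with coordinates in $S$, one of which equals $1$. For $j\in J^+$, let $c_j$ be that coordinate of $\bx_j$, and write
\[ \bx_j=c_j\bh+\bu_j. \]
Let $\Delta_{\bh}$ be the determinant of the $mr\times mr$ matrix $(\partial H_{i,\gamma}/\partial c_j)$, and let $Z_{\bh}\subseteq Z_S$ be the open subscheme where $\Delta_{\bh}\neq0$.

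\begin{lem}\label{lem:coords}
The functions $s$ and $\theta$, the coordinates of the $\bx_{0,\nu}$, and the $e+r-1$ remaining coordinates of each $\bu_j$ identify $Z_{\bh}$ with an open subscheme of an affine space over $S$. A special point of $Z_S$ lies in $Z_{\bh}$ provided that $\lambda(\bh)\neq0$ there.
\end{lem}

\begin{proof}
Since $Q_{i,\gamma}(\bh)=0$, the polynomial $Q_{i,\gamma}(c_j\bh+\bu_j)$ has degree at most one in $c_j$. The first sum in $H_{i,\gamma}$ is linear in the $\bx_j$ with $j\in J^+$. So the equations of $Z_S$ form a square linear system in the unknowns $c_j$. Its determinant is $\Delta_{\bh}$, a polynomial in the other variables. Cramer's rule gives the first assertion.

Where $b=0$, the matrix is block diagonal, with $m$ blocks equal to $\tau\lambda(\bh)\,(\eta_\gamma(\bx_{0,\nu}))_{\gamma,\nu}$. This gives the second assertion.
\end{proof}

The vectors $\be_\gamma$ are zeros for every $n$, and $\lambda(\be_\gamma)=1$. Take $S=k_0[t]$ and put
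\[ X=\bigcap_{\gamma\in\Gamma}Z_{\be_\gamma}. \]
This affine open subscheme of $Z$ contains all special points. It is $\Gamma$-stable, because $\Gamma$ permutes both the equations and the $\be_\gamma$. By Lemma~\ref{lem:coords} it is isomorphic to a nonempty open subset of an affine space over $k_0$, whose dimension does not depend on $n$. In particular $X$ is smooth and geometrically integral. The $\bx_j$ do not all vanish at any point of $X$, since the $H_{i,\gamma}$ are homogeneous quadratic in them.

Name the coordinates given by $\be_1$ as $y_{N+1},\ldots,y_d$. Then
\[ \mc F(X)=k_0(y_1,\ldots,y_d). \]
Let $\rho_n$ be the action of $G$ on this field which is the given action on $\mc F$ and the action through $\Gamma$ on $k_0(X)$. Cramer's rule computes the images of the generators of $G$ from the forms $q_i$, and hence from $n$.

\begin{proof}[Proof of Theorem~\ref{thm:general}(1)]
Let $n\in\varnothing'$. Proposition~\ref{prop:coding} gives a nontrivial common zero $\bh$ of the $Q_{i,\gamma}$ over $\mc K$ with all $\eta_\gamma(\bh)=0$. Scale it so that one coordinate is $1$. Since $\lambda(\bh)$ is a nonzero polynomial in $s_{0,1}$ over $\mc K$, some special point of $Z_{\mc K}$ lies in $Z_{\bh}$. So the integral open subschemes $Z_{\bh}$ and $X\otimes_{k_0[t]}\mc K$ of $Z_{\mc K}$ meet. They therefore have the same function field.

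Thus $t$ and the coordinates attached to $\bh$ form a generating transcendence basis of $k_0(X)$. Because $\eta_\gamma(\bh)=0$, this basis consists of $\Gamma$-invariant functions together with the blocks $(\eta_\gamma(\bx_j))_{\gamma\in\Gamma}$, for $j\in J$. Over $\mc F$ we may replace each block by the $r$ functions
\[ \sum_{\gamma\in\Gamma}\gamma(\omega_\nu)\,\eta_\gamma(\bx_j)\qquad(1\leq\nu\leq r). \]
This is an invertible linear substitution, and the new functions are fixed by $\rho_n(G)$. So $\mc F(X)$ is generated over $\mc F$ by $d-N$ algebraically independent invariants. The automorphism over $\mc F$ sending them to $y_{N+1},\ldots,y_d$ is the required conjugation.
\end{proof}

\section{The Obstruction to Conjugacy}\label{sec:obstruction}

We keep the notation of \S\ref{sec:construction}, and we assume throughout this section that $n\notin\varnothing'$. Write $\pr$ for the projection of $X$ to the coordinates $(t,s,\theta)$. We will show that a rational curve of $\sigma$-points which starts above $\beta$ must also end above $\beta$. A conjugation would give a curve that does not.

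\subsection{A valued difference field}
Take independent variables $t^*,s^*$ over $k$, give $k(t^*,s^*)$ the Gauss valuation, and adjoin a root $\theta^*$ of $b(t^*,s^*,\theta)$. The polynomial $b$ is monic with irreducible reduction. So the valuation extends with residue field $\mc L$, and $(t^*,s^*,\theta^*)$ reduces to $\beta$. Now adjoin $y=(y_1,\ldots,y_N)$ with the Gauss valuation, and let $\Omega$ be the completion. Its value group is $\Q$, and its residue field is $\mc L(y)$.

Let $\sigma$ fix $k(t^*,s^*,\theta^*)$ and act on $y$ as $g$ does. By good reduction, $\sigma$ preserves the valuation, and so it extends to an automorphism of $\Omega$. Its fixed field $\mc C$ is closed in $\Omega$, hence complete, and contains $k$ and $\mc F_0$. The induced automorphism $\bar\sigma$ of $\mc L(y)$ fixes $\mc L$. It sends the $y_i$ to algebraically independent elements of $\kappa(y)$.

We consider $\sigma$-points of $X$ for the map $g$. These are the points for which $t$, $s$, $\theta$ and all $z_a(\bx_j)$ are fixed by $\sigma$, and
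\[ \sigma(\eta_\gamma(\bx_j))=\eta_{g\gamma}(\bx_j)\qquad\text{for all }\gamma\text{ and }j. \]

\begin{lem}\label{lem:dense}
The $\sigma$-points $a\in X(\Omega)$ such that $\pr(a)$ reduces to $\beta$ are Zariski dense in $X_\Omega$.
\end{lem}

\begin{proof}
There is one such point: take the special point above $(t^*,s^*,\theta^*)$ with $z_a(\bx_{0,\nu})=0$ and $\eta_\gamma(\bx_{0,\nu})=\gamma(\omega_\nu)$.

Let $X'$ be the $\mc F_0$-variety whose coordinate ring consists of the $\Gamma$-invariants of $\mc F_1\otimes_{k_0}k_0[X]$. By Galois descent, $X'_{\mc F_1}=X_{\mc F_1}$. An $\mc F_1$-homomorphism from $\mc F_1\otimes_{k_0}k_0[X]$ to $\Omega$ intertwines $g$ and $\sigma$ if and only if it maps the invariants into $\mc C$. So the $\sigma$-points are exactly the elements of $X'(\mc C)$.

Now $X'$ is smooth and geometrically integral, and $\mc C$ is complete and nontrivially valued. By the implicit function theorem, every nonempty open subset of $X'(\mc C)$ for the valuation topology is Zariski dense in $X'_{\mc C}$, and hence in $X'_\Omega$. The condition that $\pr(a)$ reduce to $\beta$ defines such a subset.
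\end{proof}

\subsection{Rational curves}

\begin{lem}\label{lem:springer}
Let $\bx=(\bx_j)_{j\in J}$ be a nonzero vector over $\mc L(y)$ such that $\bar\sigma(\bx)$ is proportional to $g(\bx)$. Then $\bar\Phi_{i,\gamma}(\beta,\bx)\neq0$ for some $i$ and $\gamma$.
\end{lem}

\begin{proof}
By (E2), the $\bar s_j$ are a regular system of parameters at an $\mc L_0$-rational point of $E^J$. So $\mc L$ has a valuation $w$ which is trivial on $\mc L_0$, has residue field $\mc L_0$, and has value group $\Z^J$ with basis $(w(\bar s_j))_{j\in J}$. Extend $w$ to $\mc L(y)$ by the Gauss valuation. By Fact~\ref{fact:gauss}, $\bar\sigma$ preserves $w$.

Write $\bar\sigma(\bx)=\mu\,g(\bx)$. Since $g$ only permutes coordinates, $w(\mu)=0$. Therefore
\begin{equation}\label{eq:values}
w(\eta_\gamma(\bx_j))=w(\eta_{g\gamma}(\bx_j))\qquad\text{for all }\gamma\text{ and }j.
\end{equation}

Suppose that $\bx_j\neq0$. Divide it by a coordinate of least value and take residues. This gives a nonzero vector over $\mc L_0(y)$. By \eqref{eq:values}, and because $g\gamma\neq\gamma$, it is not a multiple of any $\be_\gamma$. Nor is it a zero of the second kind in \eqref{eq:zeros}. Otherwise, specializing $y$ would give a nontrivial zero of the $\bar q_i$ over $\mc L_0$, contrary to Proposition~\ref{prop:coding}(2). So it is not a common zero of the $\bar Q_{i,\gamma}$.

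It follows that the vector $\big(\bar s_j\bar Q_{i,\gamma}(\bx_j)\big)_{i,\gamma}$ has value exactly $w(\bar s_j)+2w(\bx_j)$. For different $j$ these values are different modulo $2\Z^J$. Hence the sum of these vectors is nonzero.
\end{proof}

We extend $\sigma$ to $\Omega(T)$ by $\sigma(T)=T$.

\begin{prop}\label{prop:curve}
Let $\psi\in X(\Omega(T))$ be a $\sigma$-point which, as a rational curve in $X$, is defined at $0$ and $\infty$. If $\pr(\psi(0))$ reduces to $\beta$, then so does $\pr(\psi(\infty))$.
\end{prop}

\begin{proof}
Map $X$ to a product of two projective spaces, by $(1:t:s:\theta)$ and by the line through $(\bx_j)_{j\in J}$. We regard $\psi$ as a morphism from $\PP^1_\Omega$ to this product. By Lemma~\ref{lem:chain} it is enough to prove the following, for each $c\in k^*$: if the first component of $\psi_c$ has the value $\beta$ at $T=0$, then it is constant.

Under this hypothesis the first component of $\psi_c$ lies generically in the affine chart. So the coordinates $t,s,\theta$ of $\psi(cT)$ are integral for the Gauss valuation. Call their reduction $\beta(T)$, so that $\beta(0)=\beta$. Represent the second component of $\psi_c$ by a vector $\bx(T)$ of polynomials over $\mc L(y)$ with $\bx(0)\neq0$. The polynomials $H_{i,\gamma}$ have coefficients in $\Lambda$ and are homogeneous in $(\bx_j)_{j\in J}$. Reducing them gives
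\begin{equation}\label{eq:reduced}
\bar b(\beta(T))\;\bar\Phi_{i,\gamma}(\beta(T),\bx(T))=0\qquad\text{for all }i\text{ and }\gamma.
\end{equation}

Since $\sigma$ fixes $c$, the point $\psi(cT)$ is a $\sigma$-point. Since $\sigma$ preserves the valuation, $\bar\sigma(\bx(T))$ is proportional to $g(\bx(T))$. The same then holds for $\bx(0)$. By Lemma~\ref{lem:springer}, one of the functions $\bar\Phi_{i,\gamma}(\beta(T),\bx(T))$ is nonzero at $T=0$. So \eqref{eq:reduced} gives $\bar b(\beta(T))=0$.

Thus $\beta(T)$ is a rational curve in $B$, over $\mc L(y)$, passing through the generic point $\beta$. Some dense open subset of $B$, defined over $\kappa$, is isomorphic to an open subset of an abelian variety. It contains $\beta$, so the curve meets it. Every rational map from $\PP^1$ to an abelian variety is constant. Hence $\beta(T)$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(2)]
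Suppose that $\rho_n(g)$ is stably conjugate over $k'$ to $g'\in\Cr_N(k')$. The map $g'$, the conjugating map, and their inverses are defined over a finitely generated $k_0$-subalgebra of $k'$. Specializing at a sufficiently general closed point, we may assume that $k'=k$. We then have a birational map
\[ \varphi\colon\A^N\times X\times\A^{D}\dashrightarrow\A^N\times\A^{D'} \]
over $k$ which intertwines $g\times g\times\mathrm{id}$ and $g'\times\mathrm{id}$. Let $U$ be the open set given by Lemma~\ref{lem:transport}.

The point $y\in\A^N(\Omega)$ is a $\sigma$-point and is generic over $k$. So the fibre of $U$ above $y$ is nonempty. By Lemma~\ref{lem:dense}, there is a $\sigma$-point $(y,a,a')\in U(\Omega)$, with $a'\in k^{D}$, such that $\pr(a)$ reduces to $\beta$. Its image $(y',u)$ under $\varphi$ is a $\sigma$-point. In particular $u\in\mc C^{D'}$.

The fibre of $\varphi(U)$ above $y'$ is open and nonempty, so it contains a point $u'\in k^{D'}$. Now
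\[ \Big(y',\ \frac{u+Tu'}{1+T}\Big) \]
is a $\sigma$-point of $\varphi(U)$ over $\Omega(T)$, and its values at $0$ and $\infty$ lie in $\varphi(U)$. Apply $\varphi^{-1}$ and project to $X$. We get a $\sigma$-point $\psi\in X(\Omega(T))$ such that $\psi(0)=a$ and $\psi(\infty)$ has coordinates in $k(y')$.

By Proposition~\ref{prop:curve}, $\pr(\psi(\infty))$ reduces to $\beta$. So the residue field of $k(y')$ contains $\mc L$, which has transcendence degree $6+|J|>N$ over $\kappa$. But $k(y')$ has transcendence degree at most $N$ over $k$, and so its residue field has transcendence degree at most $N$ over $\kappa$. This is a contradiction.
\end{proof}

\section{Applications to Cremona Groups and Extensions of Automorphisms}\label{sec:applications}

\subsection{Conjugacy and linearization}

\begin{proof}[Proof of Theorem~\ref{thm:recog}]
Choose $g\in G$ acting nontrivially on the given orbit. Then choose a prime $p\equiv1\pmod3$ at which $g$ has good reduction, and apply Theorem~\ref{thm:general} in case (a). Each $\rho_n$ is injective because it extends the action on $\mc F$.
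\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lin}]
Apply Theorem~\ref{thm:recog} to the regular action of $G$ on $N=|G|$ variables. If $n\in\varnothing'$, then $\rho_n$ is linearizable over $\Q$.

Over an algebraically closed field of characteristic zero, a projective linear map of finite order can be written as $y_i\mapsto\zeta^{a_i}y_i$, with $\zeta$ a root of unity. A monomial change of variables makes $a_i=0$ for $i>1$. So the map is conjugate to an element of $\Cr_1$. Hence $\rho_n$ is not stably linearizable when $n\notin\varnothing'$. Both conclusions persist when variables are added.
\end{proof}

A finite field has no nontrivial valuation. To treat it we turn $\tau$ into one of the variables, and we use an eigenvalue to force every conjugation to respect this variable.

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
For $\mathbb F=\Q$, apply Theorem~\ref{thm:recog} to the group generated by $y_1\mapsto-y_1$.

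For $\mathbb F=\Fp$ we use case (b). Put $u=1+\tau$, and let $g\in\Cr_3(\Fp(\tau))$ exchange $y_1$ and $y_2$ and send $y_3$ to $uy_3$. It has good reduction. Apply Theorem~\ref{thm:general} with $G=\langle g\rangle$ and $I=\{y_1,y_2\}$. Regard $\sigma=g$ and $\sigma_n=\rho_n(g)$ as automorphisms of $\Fp(u,y_1,\ldots,y_d)$, that is, as elements of $\Cr_{d+1}(\Fp)$. They are conjugate if $n\in\varnothing'$.

Conversely, suppose that $\varphi\sigma_n\varphi^{-1}=\sigma$, where $\varphi$ is a $k'$-automorphism of $k'(u,y_1,\ldots,y_{d'})$ for some $k'\supseteq\Fp$ and $d'\geq d$. Since $\Gamma$ has order two, $\sigma_n^2=\sigma^2$. So $\varphi$ commutes with $\sigma^2$.

The automorphism $\sigma^2$ multiplies $y_3$ by $u^2$, and it fixes the field $\mc M$ generated over $k'$ by the other variables. As $u^2$ is not a root of unity, the only closed points of $\PP^1_{\mc M}$ with finite orbit are $y_3=0$ and $y_3=\infty$. So $\sigma^2(f)/f\in\mc M$ only when $f\in\mc M^*y_3^{\Z}$. It follows that $\mc M$ is the fixed field of $\sigma^2$, and that the quotients $\sigma^2(f)/f$ lying in $\mc M$ form the infinite cyclic group generated by $u^2$. The map $\varphi$ preserves this group. Hence $\varphi(u)=\pm u^{\pm1}$.

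The substitutions
\[ (u,y_3)\mapsto(u^{-1},y_3^{-1})\qquad\text{and}\qquad(u,y_3)\mapsto(-u,(y_1-y_2)y_3) \]
both commute with $\sigma$. Composing $\varphi$ with them as needed, we may assume that $\varphi(u)=u$. Then $\varphi$ is a stable conjugation over $k'(\tau)$, and Theorem~\ref{thm:general}(2) gives $n\in\varnothing'$.
\end{proof}

\subsection{Fixed fields and extensions}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
We use the construction of \S\ref{sec:construction} with $I=\{y_1,-y_1\}$ and $\Gamma=\{1,g\}$. Put
\[ \eta_j^{\pm}=\eta_1(\bx_j)\pm\eta_g(\bx_j),\qquad H_i^{\pm}=H_{i,1}\pm H_{i,g},\qquad \zeta=\eta^-_{0,1}. \]
Let $a_0\in X$ be a special point with $\bx_{0,1}=\be_1$, $\bx_{0,2}=\be_g$, and $s_{0,1}+s_{0,2}\neq0$. Since $\zeta(a_0)=1$, the function $\zeta$ is nonzero on $X$. Also $g(\zeta)=-\zeta$. So the fixed field of $\Gamma$ in $\Q(X)$ is generated by
\begin{equation}\label{eq:gens}
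t,\ s,\ \theta,\qquad z_a(\bx_j),\qquad \eta^+_j,\qquad \eta_j^-/\zeta\ \ (j\neq(0,1)),\qquad \zeta^2.
\end{equation}
This list has $\dim X+2m$ members. We will eliminate $2m$ of them.

The forms $Q_{i,1}+Q_{i,g}$ are the $2q_i$, the $z_a\eta^+$, and, for $i=m$, the form $\frac12\big((\eta^+)^2-(\eta^-)^2\big)$. Each form $Q_{i,1}-Q_{i,g}$ is either $0$ or some $z_a\eta^-$. Hence the $2m-1$ equations
\[ H_i^+=0\quad(i<m),\qquad H_i^-/\zeta=0\quad(i\leq m) \]
involve only the generators \eqref{eq:gens} other than $\zeta^2$. They form a linear system in the $2m-1$ unknowns $\eta^+_j$ with $j\in J^+\setminus\{(m,2)\}$. At $a_0$ its matrix is block diagonal, with $m-1$ blocks $\tau\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ and one block $(\tau)$. So its determinant is nonzero on $X$, and these unknowns can be eliminated.

The remaining equation $H_m^+=0$ is linear in $\zeta^2$, with coefficient
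\[ \frac b2\sum_{j\in J}s_j(\eta_j^-/\zeta)^2. \]
The sum is nonzero at $a_0$. Also $b\neq0$ in $\Q(X)$, because $t,s,\theta$ are algebraically independent there. So $\zeta^2$ can be eliminated too.

The $\dim X$ generators that remain, together with $y_1/\zeta$, generate the fixed field of $\rho_n(g)$ in $\Q(X)(y_1)$. There are $d$ of them, so they are algebraically independent. All of these calculations are uniform in $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
Let $\mc M_n$ be the fixed field of the involution $\rho_n(g)$ just considered. It contains $f=y_1^2$, and $\mc M_n(y_1)=\Q(y_1,\ldots,y_d)$. Let $f'$ be a new variable. Theorem~\ref{thm:fixed} identifies $\mc M_n(f')$ with the field of rational functions in $d+1$ variables, and we can compute $f$ and $f'$ in these variables.

If $n\in\varnothing'$, then $\mc M_n$ is purely transcendental over $\Q(f)$, by Theorem~\ref{thm:general}(1). So the exchange of $f$ and $f'$ extends to $\mc M_n(f')$.

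Conversely, suppose that it extends. The field $\mc M_n(f')$ is purely transcendental over $\Q(f')$, and hence also over $\Q(f)$. Then $\Q(y_1,\ldots,y_d,f')$ is generated over $\Q(y_1)$ by algebraically independent elements fixed by the involution. So $\rho_n(g)$ is stably conjugate to $g$, and $n\in\varnothing'$.
\end{proof}

The rank $d$ in our theorems is large, and we have not estimated it. Our construction also needs a nontrivial finite orbit, and over finite fields it gives only automorphisms of infinite order. The following questions remain.

\begin{ques}
Is conjugacy decidable in $\Cr_3(\overline{\Q})$? For large $d$, can one recognize the conjugates of the translation $y_1\mapsto y_1+1$ in $\Cr_d(\overline{\Q})$? Is the linearization problem decidable over $\overline{\mathbb F}_p$?
\end{ques}

\end{document}
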